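# Uniqueness of positive solutions of $(-\Delta)^s u+\lambda u=u^p$ in $\mathbb R^N$ and in the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(-\Delta)^su+u=u^p$ has exactly one positive solution in $H^s(\mathbb R^N)$ up to translations, for all $N\ge1$, $0<s<1$ and subcritical $p>1$. This is the fractional analogue of Kwong's theorem, and it removes the ground state hypothesis from the theorem of Frank, Lenzmann and Silvestre. We also prove uniqueness and nondegeneracy of positive solutions of the Dirichlet problem in a ball, including the critical fractional Brezis–Nirenberg problem. The main step uses a Pohozaev identity on concentric balls to show that every positive solution has Morse index one.

## 1. Introduction

Let $N\ge1$ and $0<s<1$. Put $p^*=\frac{N+2s}{N-2s}$ if $N>2s$, and $p^*=\infty$ otherwise. Let $B$ be the unit ball and $\lambda_1$ the first Dirichlet eigenvalue of $(-\Delta)^s$ in $B$. We study

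$$(-\Delta)^su+\lambda u=u^p\ \text{ in }\Omega,\qquad u\in\mathcal H:=\{v\in H^s(\mathbb R^N):v=0\text{ outside }\Omega\},\tag{1}$$

in two cases:

* **(I)** $\Omega=\mathbb R^N$, $\lambda>0$, $1<p<p^*$.
* **(II)** $\Omega=B$, $\lambda>-\lambda_1$, $1<p\le p^*$, $p<\infty$.

A *positive solution* is a nonnegative, nonzero weak solution. Its *Morse index* is the maximal dimension of a subspace of $\mathcal H$ on which

$$Q(\phi)=\|(-\Delta)^{s/2}\phi\|_2^2+\lambda\int\phi^2-p\int u^{p-1}\phi^2$$

is negative definite.

**Theorem 1.** *In both cases, every positive solution $u$ of (1) has Morse index one. The space of solutions $\phi\in\mathcal H$ of $(-\Delta)^s\phi+\lambda\phi=pu^{p-1}\phi$ in $\Omega$ is $\operatorname{span}\{\partial_1u,\dots,\partial_Nu\}$ in case (I), and $\{0\}$ in case (II).*

**Theorem 2.** *In case (I), problem (1) has exactly one positive solution up to translations. In case (II), it has exactly one positive solution if $p<p^*$, and at most one if $p=p^*$.*

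For $p=p^*$, $N\ge4s$ and $-\lambda_1<\lambda<0$, a positive solution in $B$ exists [24]. So the fractional Brezis–Nirenberg problem in the ball then has exactly one.

### Previous results

For $s=1$, uniqueness is due to Kwong [19] in $\mathbb R^N$. In the ball it is due to Gidas–Ni–Nirenberg, Kwong, Kwong–Li, Srikanth and others [15, 19, 20, 25]. These proofs use ordinary differential equations.

*The whole space, $s<1$.* Frank and Lenzmann [12] for $N=1$, and Frank, Lenzmann and Silvestre [13] for all $N$, proved uniqueness and nondegeneracy of *ground states*. In [13] these are the positive solutions assumed to have Morse index one. Frank asked whether every positive solution is a ground state; see [18] and the discussion in [9]. Uniqueness among all positive solutions was known in the following cases, all with $N=1$:

* $s=\frac12$, $p=2$ (Amick and Toland [1]);
* $s>\frac16$, $p=2$ (Fall and Weth [8]);
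* $s\ge\frac13$ and $p\le\frac{1+s}{1-s}$, with $p<3$ if $s=\frac12$; or $\frac14\le s<\frac13$ and $p\le\frac32$; or $\frac15\le s<\frac14$ and $p\le\frac54$ (Jiang, Zeng and Zhou [18], November 2026).

The paper [18] also treats other nonlinearities and lists work on higher dimensions as in preparation.

*The ball, $s<1$.* For $\lambda\ge0$ and $p<p^*$, Fall and Weth [9] proved uniqueness and nondegeneracy of ground states. DelaTorre and Parini [5] did so independently for $\lambda=0$, and asked about general positive solutions. See also [7]. Uniqueness among all positive solutions was proved for $N=1$, $\lambda=0$ in [8]. For $N\ge2$ it was known in perturbative regimes: $s$ or $p$ close to $1$ [6], and slightly subcritical $p$ [26].

### What is new

Theorems 1 and 2 need no assumption on the energy or the Morse index, and hold for all $N$ and $s$. In case (I) they settle the problem in the entire subcritical range. In case (II) they also cover $\lambda<0$ and $p=p^*$. There, to our knowledge, only perturbative results were available even for least energy solutions.

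### Method

Our proof has points in common with two arguments that d'Avenia, Siciliano and Squassina [4, §§4, 6] use for the fractional Choquard equation. They obtain Morse index one from positivity of the second variation on a hyperplane, which holds for minimizers. They also obtain a Pohozaev identity from the dilations $u(tx)$, using a cutoff whose radius tends to infinity. We use a Pohozaev identity at every finite radius in place of minimality. There are three steps.

1. The function $\theta=-ru'/u$ lies above its own weighted mean over $\{|x|<r\}$ (Section 3).
2. The same holds for $\phi/u$, where $\phi$ is a suitable second radial eigenfunction (Section 4).
3. These two functions therefore have nonnegative covariance, and the dilation identity gives a strict lower bound for the second eigenvalue (Section 5).

For the Choquard equation with $s=1$, Fan, Li and Zhang [10] replace $(\phi/u)'$ by its modulus and then apply the dilation identity. Steps 2 and 3 are a nonlocal counterpart of that scheme. Their replacement increases the fractional energy, so we use a different one. It gives only monotonicity in the mean, which is why Step 1 is needed. We use no earlier uniqueness or oscillation theorem.

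## 2. Preliminaries

Fix a positive solution $u$. Put $q=p+1$ and $f(t)=t^p-\lambda t$. Let $R=\infty$ in case (I). In case (II) let $R=1$ and $\delta(x)=1-|x|$. We identify radial functions with their profiles. For $N=1$, radial means even.

Let $K(x)=C_{N,s}|x|^{-N-2s}$ be the kernel of $(-\Delta)^s$, and set

$$[v,w]=\frac12\iint K(x-y)(v(x)-v(y))(w(x)-w(y))\,dx\,dy,\qquad (v,w)=[v,w]+\lambda\int vw.$$

Then $\|v\|=(v,v)^{1/2}$ is an equivalent norm on $\mathcal H$. Orthogonality always refers to this scalar product.

### 2.1. Quoted results

**(F1)** [13, Proposition 3.1]. In case (I), after a translation which we now fix, $u$ is radial and strictly decreasing. It lies in $H^{2s+1}\cap C^\infty$ and is bounded above and below by positive multiples of $(1+|x|)^{-N-2s}$.

**(F2)** [13, Lemmas C.1, C.2]. Let $d\ge1$ and $\lambda>0$. On $\mathbb R^d$, the operator $((-\Delta)^s+\lambda)^{-1}$ is convolution with a positive, radially decreasing, integrable function. Suppose that $V$ is bounded and tends to $0$ at infinity, and that $v\in L^2(\mathbb R^d)$ solves $(-\Delta)^sv+\lambda v=Vv$. Then $|v|\le C(1+|x|)^{-d-2s}$, and $|x|^{d+2s}v(x)$ has a finite limit at infinity.

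**(F3)** [22], [9, Lemma 2.1]. Let $\Omega=B$, and let $v\in\mathcal H$ solve $(-\Delta)^sv=Vv+g$ in $B$ with $V,g$ bounded. Then $v\in C^s(\mathbb R^N)$, and $v/\delta^s$ extends continuously to $\overline B$. If $V=0$, then $\|v\|_{C^s}\le C\|g\|_\infty$. In any domain, bounded solutions are smooth in the interior when $V$ and $g$ are.

**(F4)** In case (II), $u$ is bounded (see [2, Proposition 2.2] for $p=p^*$). It is positive and smooth in $B$, and it is radial and strictly decreasing [17]. By Hopf's lemma [16], $u/\delta^s$ has a boundary value $\gamma>0$. By [23, Theorems 1.1, 1.4], the $C^s$ seminorm of $\nabla u$ on $\{\delta\ge\varepsilon\}$ is at most $C/\varepsilon$, and

$$c\int u^q-2s\lambda\int u^2=\Gamma(1+s)^2|\mathbb S^{N-1}|\gamma^2.\tag{2}$$

Here and below, in both cases,

$$c:=2s-\frac{N(p-1)}{q}\ge0 .$$

We also use the classical expansion of the symmetric radial kernel $k(r,\rho)=\int_{\mathbb S^{N-1}}K(re_1-\rho\sigma)\,d\sigma$. For $0\le r<\rho$,

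$$k(r,\rho)=\sum_{n\ge0}\kappa_n\,r^{2n}\rho^{-N-2s-2n},\qquad \kappa_n=C_{N,s}|\mathbb S^{N-1}|\frac{(\frac N2+s)_n(1+s)_n}{(\frac N2)_n\,n!}>0.\tag{3}$$

This follows from Pizzetti's series for spherical means and $\Delta|x|^{-a}=a(a+2-N)|x|^{-a-2}$. In particular, $k(\cdot,\rho)$ is increasing on $(0,\rho)$, a fact also exploited in [9, 11].

### 2.2. The dilation field

Put $z=x\cdot\nabla u$ in $\Omega$ and $z=0$ outside $\Omega$. Let

$$\theta(r)=-\frac{ru'(r)}{u(r)}\ge0\qquad(0\le r<R),$$

so that $z=-\theta u$ in $\Omega$.

**Lemma 3.** *We have $u,\nabla u,z\in L^1(\mathbb R^N)$. In case (I), $\theta(r)\to N+2s$ as $r\to\infty$. In case (II), $u'(r)\sim-s\gamma(1-r)^{s-1}$ and $\theta(r)\to\infty$ as $r\to1$.*

*Proof.* (I) For radial $v\in H^1(\mathbb R^N)$, regard $v^\sharp=-v'/r$ as a radial function in $L^2(\mathbb R^{N+2})$. The unitary Fourier transforms of $v$ and $v^\sharp$ have the same radial profile. This is Bochner's relation; it can be checked on Gaussians and extended by density.

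Applying it to $u$ and $u^p$ gives $(-\Delta)^su^\sharp+\lambda u^\sharp=pu^{p-1}u^\sharp$ in $\mathbb R^{N+2}$. By (F2), $-r^{N+2s+1}u'(r)$ has a finite limit $L$. Integration gives $r^{N+2s}u(r)\to L/(N+2s)$, and $L>0$ by (F1).

(II) The functions $t\mapsto\varepsilon^{-s}u(1-\varepsilon t)$ converge uniformly on $[1,2]$ to $\gamma t^s$ as $\varepsilon\to0$. By (F4) they are bounded in $C^{1,s}([1,2])$, so they converge in $C^1$. Evaluate the derivative at $t=1$.

In both cases, integrability follows from these asymptotics. ∎

Let $u_t(x)=u(tx)$ for $t\ge1$. Then $u_t\in\mathcal H$, and $(-\Delta)^su_t=t^{2s}f(u_t)$ in $t^{-1}\Omega$. Dilations act continuously on $L^1$. Hence, as $t\downarrow1$,

$$\frac{u_t-u}{t-1}\to z,\qquad \frac{t^{2s}f(u_t)-f(u)}{t-1}\to Z:=f'(u)z+2sf(u)\qquad\text{in }L^1(\mathbb R^N).\tag{4}$$

From this, and from differentiating (1), we obtain

$$(-\Delta)^sz=Z,\qquad(-\Delta)^s\partial_iu=f'(u)\,\partial_iu\qquad\text{in }\Omega.\tag{5}$$

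These equations hold in distributions. They also hold pointwise, because $z$ and $\partial_iu$ are integrable on $\mathbb R^N$ and smooth in $\Omega$.

**Lemma 4.** *Let $w\in\mathcal H\cap L^\infty$ solve $(-\Delta)^sw=g$ weakly in $\Omega$, with $g\in L^2\cap L^\infty$. In case (II), assume that $w=o(\delta^s)$ uniformly at $\partial B$. Then $\int_\Omega zg=\int_\Omega wZ$.*

*Proof.* In case (I), $\int gu_t=[w,u_t]=t^{2s}\int wf(u_t)$. Differentiate at $t=1$ using (4).

In case (II), let $\Lambda(x)=\mathbf 1_{\{|x|>1\}}\int K(x-y)u(y)\,dy$. Since $u\in C^s$, we have $0\le\Lambda\le C(|x|-1)^{-s}$ for $|x|>1$. Also $\Lambda=O(|x|^{-N-2s})$ at infinity, so $\Lambda\in L^1$. Away from $\partial B$,

$$(-\Delta)^su=f(u)-\Lambda .$$

This identity holds in $\mathcal D'(\mathbb R^N)$. Indeed, for a standard mollifier $\eta_\varepsilon$,

$$(-\Delta)^s(u*\eta_\varepsilon)(x)=\int(u(x-y)-u(x))\,(-\Delta)^s\eta_\varepsilon(y)\,dy=O(\varepsilon^{-s}).$$

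So the $\varepsilon$-neighbourhood of $\partial B$ contributes only $O(\varepsilon^{1-s})$ in $L^1$.

Now rescale the identity and test it with $w$, which is justified by mollifying $w$. We get

$$\int gu_t=[w,u_t]=t^{2s}\int wf(u_t)-t^{2s}\int_{1/t<|x|<1}w(x)\Lambda(tx)\,dx .$$

The last integral is $o((t-1)^s)\cdot O((t-1)^{1-s})=o(t-1)$. Conclude by (4). ∎

### 2.3. Running means

For $j\in\{1,2,q\}$ define

$$d\nu_j=u(r)^jr^{N-1}dr,\qquad M_j(r)=\nu_j((0,r)),\qquad E_jg(r)=\frac1{M_j(r)}\int_0^rg\,d\nu_j .$$

Each $\nu_j$ is a finite measure on $(0,R)$. For $g,h$ continuous on $[0,R)$, differentiation gives

$$(E_jg)'=\frac{M_j'}{M_j}(g-E_jg),\tag{6}$$

$$\int_0^rgh\,d\nu_j-M_j(r)\,E_jg(r)\,E_jh(r)=\int_0^r(g-E_jg)(h-E_jh)\,d\nu_j.\tag{7}$$

Integrating $(r^Nu^j)'=(N-j\theta)u^jr^{N-1}$ gives

$$rM_j'=r^Nu^j=(N-jE_j\theta)M_j.\tag{8}$$

In particular, $E_q\theta<N/q$ on $(0,R)$, and $E_q\theta(R)=N/q$.

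## 3. The Pohozaev identity at every radius

In $\Omega$, define the radial function $D=u(-\Delta)^sz-z(-\Delta)^su$, and put

$$\Phi(r)=\int_0^rD(\rho)\rho^{N-1}d\rho.$$

We compute $\Phi$ in two ways.

First, (1) and (5) give $D=(p-1)u^pz+2s(u^q-\lambda u^2)$. By (8),

$$\Phi(r)=\frac{p-1}{q}\,r^Nu(r)^q+P(r),\qquad P:=cM_q-2s\lambda M_2.\tag{9}$$

In case (I), Lemma 4 with $w=u$ gives $\int D=0$. In case (II) we have (2). Thus

$$P(R)=0\ \text{ in case (I)},\qquad P(R)>0\ \text{ in case (II)}.\tag{10}$$

Second, by the definition of $(-\Delta)^s$,

$$D(x)=\mathrm{P.V.}\int K(x-y)\big(z(x)u(y)-u(x)z(y)\big)\,dy.\tag{11}$$

For $r<R$, the truncated integrals converge uniformly on $\{|x|\le r\}$. The integrand is antisymmetric in $(x,y)$, so

$$|\mathbb S^{N-1}|\,\Phi(r)=\int_{|x|<r}\int_{|y|>r}K(x-y)\big(z(x)u(y)-u(x)z(y)\big)\,dy\,dx.\tag{12}$$

This integral converges absolutely. Near the diagonal the bracket is $O(|x-y|)$, and $x,y$ lie on opposite sides of a sphere.

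Comparing the two computations gives the main estimate of the paper.

**Proposition 5.** *$\theta\ge E_q\theta$ on $(0,R)$.*

*Proof.* Write $\bar\theta=E_q\theta$, and suppose that $\theta(r_0)<\bar\theta(r_0)$ for some $r_0\in(0,R)$.

**Step 1: choice of a radius.** We have $\bar\theta(r_0)>0=\bar\theta(0)$, and $\bar\theta'(r_0)<0$ by (6). So $\bar\theta$ attains its maximum over $[0,r_0]$ at an interior point $r_1$. There

$$\theta(r_1)=\bar\theta(r_1)>\theta(r_0).$$

By Lemma 3 and (8), $\lim_{r\to R}\theta(r)>N/q>\theta(r_0)$. Hence $\theta$ attains its minimum $\beta$ over $[r_1,R)$ at an interior point $r_*$. We have

$$\theta(r_*)=\beta,\qquad\theta'(r_*)=0,\qquad\theta\ge\beta\text{ on }[r_1,R),\qquad0\le\beta<\bar\theta(r_1)<N.$$

Consider $\Psi(\rho)=\int_0^\rho(\theta-\beta)\,d\nu_q=M_q(\rho)(\bar\theta(\rho)-\beta)$. It is nondecreasing on $[r_1,r_*]$. For $0\le\rho<r_1$,

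$$\Psi(\rho)\le M_q(\rho)(\bar\theta(r_1)-\beta)<\Psi(r_1).$$

Thus $\int_\rho^{r_*}(\theta-\beta)\,d\nu_q\ge0$ for all $\rho\in[0,r_*]$, with strict inequality for $\rho<r_1$. By the layer cake formula,

$$\int_0^{r_*}(\theta-\beta)\,W\,d\nu_q>0\tag{13}$$

for every continuous nondecreasing $W$ on $[0,r_*]$ that is positive on $(0,r_*]$.

**Step 2: formula (9) gives $r_*\Phi'(r_*)\le(N-\beta)\Phi(r_*)$.** Taking $W=1$ and $W=u^{2-q}$ in (13) shows that $E_q\theta(r_*)>\beta$ and $E_2\theta(r_*)>\beta$. By (8) and $\theta(r_*)=\beta\geq0$, each of the three functions $g=r^Nu^q,\ M_q,\ M_2$ satisfies

$$r_*g'(r_*)\le(N-\beta)\,g(r_*).\tag{14}$$

If $\lambda\le0$, then $\Phi$ is a linear combination of these functions with nonnegative coefficients, so it satisfies (14).

If $\lambda>0$, note that $M_2/M_q=E_q(u^{1-p})$ is increasing, being the running mean of an increasing function. So $P/M_q=c-2s\lambda M_2/M_q$ is decreasing. By (10) it is nonnegative. At $r_*$ we therefore have

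$$r_*P'\le\frac P{M_q}\,r_*M_q'\le(N-\beta)P .$$

Again $\Phi$ satisfies (14).

**Step 3: formulas (11) and (12) give $r_*\Phi'(r_*)>(N-\beta)\Phi(r_*)$.** Put

$$U(t)=\frac{u(r_*t)}{u(r_*)},\qquad\psi(t)=-tU'(t)-\beta U(t).$$

For $r_*t<R$ we have $\psi(t)=U(t)(\theta(r_*t)-\beta)$. For $r_*t>R$ both functions vanish. For $n\ge0$ define

$$a_n=\int_0^1U\,t^{N+2n-1}dt,\qquad b_n=\int_1^\infty U\,t^{-2s-2n-1}dt,$$

$$X_n=\int_0^1\psi\,t^{N+2n-1}dt,\qquad Y_n=\int_1^\infty\psi\,t^{-2s-2n-1}dt.$$

Clearly $a_n,b_n>0$. Since $\psi\ge0$ on $(1,\infty)$, we have $Y_n\ge0$. Taking $W=r^{2n}u^{1-q}$ in (13) gives $X_n>0$. Integration by parts with $U(1)=1$ gives

$$(N+2n-\beta)\,a_n=1+X_n,\qquad Y_n=1-(2s+2n+\beta)\,b_n<1.$$

Consequently, for every $n$,

$$(N-\beta)(a_nY_n-b_nX_n)\le(N+2n-\beta)\,a_nY_n=(1+X_n)Y_n<X_n+Y_n.\tag{15}$$

The integrands in (11) and (12) do not change if $z$ is replaced by $z+\beta u=-u(r_*)\psi(|\cdot|/r_*)$. Put $C_*=r_*^{N-2s}u(r_*)^2$. Using $\psi(1)=0$, polar coordinates and (3), we find

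$$r_*\Phi'(r_*)=r_*^ND(r_*)=C_*\int_0^\infty k(1,t)\psi(t)\,t^{N-1}dt=C_*\sum_{n\ge0}\kappa_n(X_n+Y_n),$$

$$\Phi(r_*)=C_*\int_0^1\!\!\int_1^\infty k(t,\tau)\big(U(t)\psi(\tau)-\psi(t)U(\tau)\big)(t\tau)^{N-1}d\tau\,dt=C_*\sum_{n\ge0}\kappa_n(a_nY_n-b_nX_n).$$

To justify these formulas, note that $\psi(1)=\psi'(1)=0$. So $|\psi(t)|+|\psi(\tau)|\le C(\tau-t)^2$ when $t\le1\le\tau$ are close to $1$. Together with Lemma 3, this shows that each term in the integrals converges absolutely. Since $\kappa_n>0$, the series may be integrated term by term.

Summing (15) against $\kappa_n$ proves the claim of Step 3, which contradicts Step 2. ∎

## 4. The second radial eigenfunction

Consider the weighted eigenvalue problem

$$(-\Delta)^s\phi+\lambda\phi=\mu\,u^{p-1}\phi\ \text{ in }\Omega,\qquad\phi\in\mathcal H.\tag{16}$$

The embedding $\mathcal H\subset L^2(\Omega,u^{p-1}dx)$ is compact. So $\mathcal H$ has an orthogonal basis of eigenfunctions, with positive eigenvalues tending to infinity. The solution $u$ is an eigenfunction with $\mu=1$.

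By (F1)–(F4), for every eigenfunction $\phi$ the quotient $\phi/u$ is smooth and bounded in $\Omega$. In case (II) it extends continuously to $\overline B$.

Define

$$\mu_2=\min\Big\{\frac{\|\phi\|^2}{\int u^{p-1}\phi^2}:\ 0\ne\phi\in\mathcal H\text{ radial},\ \int u^p\phi=0\Big\}.\tag{17}$$

The constraint says that $\phi\perp u$. The minimum is attained, and every minimizer solves (16) with $\mu=\mu_2$.

We use the ground state representation (cf. [14]). For bounded $h$ put

$$\mathcal E(h)=\frac12\iint K(x-y)\,u(x)u(y)\,(h(x)-h(y))^2\,dx\,dy.$$

Then $uh\in\mathcal H$ if and only if $\mathcal E(h)<\infty$, and in that case

$$\|uh\|^2=\mathcal E(h)+\int u^qh^2.\tag{18}$$

The equivalence holds because $u(x)h(x)-u(y)h(y)$ differs from $\sqrt{u(x)u(y)}\,(h(x)-h(y))$ by at most $\|h\|_\infty|u(x)-u(y)|$. If $\mathcal E(h)<\infty$, then $\mathcal E(h^2)<\infty$, so we may test (1) with $uh^2$. This gives (18), by the algebraic identity

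$$(ah_1-bh_2)^2=(a-b)(ah_1^2-bh_2^2)+ab(h_1-h_2)^2.\tag{19}$$

**Proposition 6.** *Problem (17) has a minimizer $\phi=uh$ with $h\ge E_1h$ on $(0,R)$.*

*Proof.* For bounded radial $h$,

$$\mathcal E(h)=|\mathbb S^{N-1}|\iint_{r<\rho}k(r,\rho)\,(h(\rho)-h(r))^2\,d\nu_1(r)\,d\nu_1(\rho).$$

Define also

$$\mathcal V(h)=\iint_{r<\rho}u(r)^pu(\rho)^p\,(h(\rho)-h(r))^2\,d\nu_1(r)\,d\nu_1(\rho).$$

Neither quantity changes when a constant is added to $h$. If $\int h\,d\nu_q=0$, then $\mathcal V(h)=M_q(R)\int h^2d\nu_q$. So by (18), the quotient in (17) at $\phi=uh$ is $1$ plus a fixed positive multiple of $\mathcal E(h)/\mathcal V(h)$.

Let $uh$ be any minimizer. Use the variable $t=M_1(r)$, which ranges over a bounded interval and turns $\nu_1$ into Lebesgue measure. Put

$$\bar h(t)=\frac1t\int_0^th,\qquad\xi=h-\bar h,$$

so that $\bar h'=\xi/t$. The function $\xi$ is bounded and continuous. It is $O(t^{1/N})$ at $0$, because $h$ is smooth in $x$. Therefore

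$$\tilde h(t)=|\xi(t)|+\int_0^t\frac{|\xi(\tau)|}{\tau}\,d\tau$$

is bounded and continuous. It is the derivative of $t\int_0^t|\xi|\tau^{-1}d\tau$, so

$$\tilde h-E_1\tilde h=|\xi|\ge0.$$

For $0<a\le b<M_1(R)$, identity (7) gives $\int_0^a(h-\bar h(a))^2dt=\int_0^a\xi^2dt$. Also $h(b)-\bar h(a)=\xi(b)+\int_a^b\xi\,t^{-1}dt$. Hence

$$\int_0^a(h(b)-h(t))^2dt=\int_0^a\xi^2\,dt+a\Big(\xi(b)+\int_a^b\frac{\xi(t)}t\,dt\Big)^2.\tag{20}$$

The same formula holds for $\tilde h$, with $|\xi|$ in place of $\xi$. So passing from $h$ to $\tilde h$ does not decrease (20), and leaves it unchanged when $a=b$. By subtraction, it does not increase $\int_a^b(h(b)-h(t))^2dt$.

Now let $W\ge0$ be monotone on $(0,b)$, and consider

$$\int_0^b(h(b)-h(t))^2\,W(t)\,dt .$$

By the layer cake formula, passing to $\tilde h$ does not decrease this integral if $W$ is nonincreasing, and does not increase it if $W$ is nondecreasing.

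For fixed $\rho$, the weight $u(r)^p$ is decreasing in $r<\rho$, while $k(r,\rho)$ is increasing by (3). Integrating in $b=M_1(\rho)$ gives

$$\mathcal V(\tilde h)\ge\mathcal V(h)>0,\qquad\mathcal E(\tilde h)\le\mathcal E(h).$$

Thus $u\,(\tilde h-E_q\tilde h(R))$ is a minimizer with the required property. ∎

From now on $h$ is the function given by Proposition 6. It is not constant. Put $m_j=E_jh(R)$. Let $\ell=0$ in case (I), and $\ell=\lim_{r\to1}h(r)$ in case (II).

**Lemma 7.** *We have $h\ge E_jh$ for $j=1,2,q$, and $m_1>m_2>m_q=0$. In case (II), $\ell\ge m_1$.*

*Proof.* By (6), $E_1h$ is nondecreasing. So for $0<\rho\le r$,

$$\int_0^\rho(h(r)-h)\,d\nu_1=M_1(\rho)\big(h(r)-E_1h(\rho)\big)\ge0 .$$

Since $u^{j-1}$ is nonincreasing, the layer cake formula gives $\int_0^r(h(r)-h)\,d\nu_j\ge0$. This says that $h\ge E_jh$.

By (6), each $E_jh$ is therefore nondecreasing. Hence

$$J_j(r):=\int_0^r(h-m_j)\,d\nu_j=M_j(r)\big(E_jh(r)-m_j\big)\le0 .$$

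The function $J_j$ vanishes at $0$ and $R$, but not identically. Since $u$ is strictly decreasing, for $i>j$ we get

$$M_i(R)(m_i-m_j)=\int_0^Ru^{i-j}J_j'\,dr=-\int_0^R(u^{i-j})'J_j\,dr<0 .$$

The equality $m_q=0$ is the constraint in (17). In case (II), letting $r\to1$ in $h\ge E_1h$ gives $\ell\ge m_1$. ∎

## 5. Proof of Theorem 1

**Proposition 8.** *$\mu_2>p$.*

*Proof.* The function $w=u(h-\ell)$ satisfies the hypotheses of Lemma 4, with $g=u^p(\mu_2h-\ell)-\lambda w$. In the identity $\int zg=\int wZ$, the terms $\lambda\int zw$ cancel. Substituting $z=-\theta u$ leaves

$$-\int\theta(\mu_2h-\ell)\,d\nu_q=\int(2s-p\theta)(h-\ell)\,d\nu_q-2s\lambda\int(h-\ell)\,d\nu_2,$$

where the integrals are over $(0,R)$. Using $\int h\,d\nu_q=0$ and $\int\theta\,d\nu_q=\frac NqM_q(R)$, we obtain

$$(\mu_2-p)\int\theta h\,d\nu_q=2s\lambda\,m_2M_2(R)+\ell\,P(R).\tag{21}$$

The right side is strictly positive. In case (I), this holds because $\lambda>0$, $m_2>0$ and $\ell=0$. In case (II), we have $P(R)>0$ and $\ell>m_2>0$. So, whatever the sign of $\lambda$, the right side is strictly larger than

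$$m_2\big(2s\lambda M_2(R)+P(R)\big)=c\,m_2M_q(R)\ge0 .$$

On the other hand, let $r\to R$ in (7). Since $m_q=0$, Proposition 5 and Lemma 7 give

$$\int\theta h\,d\nu_q=\int(\theta-E_q\theta)(h-E_qh)\,d\nu_q\ge0 .$$

Together with (21), this forces $\mu_2>p$. ∎

The nonradial directions are treated in [7, 8, 13]. We include a short proof that covers all our cases.

**Lemma 9.** *Let $e$ be a unit vector, and let $w\in\mathcal H$ be odd under the reflection $x^*=x-2(x\cdot e)e$. Then $Q(w)\ge0$, with equality only if $w$ is a multiple of $\partial_eu$.*

*Proof.* Let $H=\{x\cdot e>0\}$ and $v=-\partial_eu$. Then $v$ is odd, and $v\ge0$ in $H$. The kernel $K^*(x,y)=K(x-y)-K(x-y^*)$ is positive on $H\times H$. If $v(x)=0$ at some $x\in H\cap\Omega$, then (5) gives

$$0=(-\Delta)^sv(x)=-\int_HK^*(x,y)v(y)\,dy<0 .$$

So $v>0$ in $H\cap\Omega$.

First let $w\in C_c^\infty(\Omega\setminus\partial H)$ be odd. Test the equation for $v$ in (5) with $w^2/v$ and use (19). Since $w/v$ is even, this gives

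$$Q(w)=\iint_{(H\cap\Omega)^2}K^*(x,y)\,v(x)v(y)\Big(\frac wv(x)-\frac wv(y)\Big)^2dx\,dy .$$

Such functions are dense among the odd elements of $\mathcal H$. Indeed, odd functions in $C_c^\infty(\Omega)$ are dense, and cutting them off near $\partial H$ produces an arbitrarily small $H^1$ error. By Fatou's lemma, the formula holds with "$\ge$" for every odd $w\in\mathcal H$. Both claims follow. ∎

*Proof of Theorem 1.* Let $\mathcal T=\operatorname{span}\{\partial_1u,\dots,\partial_Nu\}$ in case (I), and $\mathcal T=\{0\}$ in case (II). By (F1) and (5), $\mathcal T$ lies in the eigenspace of (16) for $\mu=p$. It is invariant under reflections through hyperplanes containing the origin.

Suppose that $\phi\ne0$ is an eigenfunction with $\mu\le p$, orthogonal to $u$ and to $\mathcal T$. For any unit vector $e$, the odd function $w(x)=\phi(x)-\phi(x^*)$ solves (16). Therefore

$$Q(w)=(\mu-p)\int u^{p-1}w^2\le0 .$$

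By Lemma 9, $w$ is a multiple of $\partial_eu$. In case (I), $w\perp\mathcal T$, so $w=0$. In case (II), $w$ is bounded while $\partial_eu$ is not (Lemma 3), so again $w=0$.

Since $e$ was arbitrary, $\phi$ is radial. Then $\mu\ge\mu_2>p$ by Proposition 8, a contradiction.

So the only eigenvalue of (16) below $p$ is the simple eigenvalue $1$, and the eigenspace for $p$ is $\mathcal T$. The eigenbasis diagonalizes $Q$, with $Q(\phi)=(1-p/\mu)\|\phi\|^2$ on each eigenspace. This proves the theorem. ∎

## 6. Proof of Theorem 2

In case (I), Theorem 2 follows from Theorem 1 and [13, Theorem 4]. The following direct argument treats both cases. It uses a normalized iteration of the type introduced by Petviashvili [21].

Let $G:\mathcal H'\to\mathcal H$ be the inverse of $(-\Delta)^s+\lambda$, so that $(Gg,w)=\int gw$. It preserves radial symmetry. It also preserves nonnegativity, as one sees by testing with the negative part of $Gg$.

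### 6.1. Subcritical exponents

Let $\mathcal C$ be the set of nonnegative radial $v\in\mathcal H$ with $\|v\|=1$. In case (I), require also that $v$ be nonincreasing. The set $\mathcal C$ is closed, and it is path connected through normalized segments. It is precompact in $L^q$ by Rellich's theorem, together with the bound $v(x)\le C|x|^{-N/2}$ in case (I).

Define

$$F(v)=G(|v|^{p-1}v),\qquad S(v)=\frac{F(v)}{\|F(v)\|},\qquad I(v)=\int|v|^q .$$

The map $F:L^q(\Omega)\to\mathcal H$ is $C^1$. We have $S(\mathcal C)\subset\mathcal C$, using (F2) in case (I). Since $p>1$, the map $u\mapsto u/\|u\|$ is a bijection from the positive solutions centred at the origin onto the fixed points of $S$ in $\mathcal C$.

*Every orbit accumulates at a fixed point.* For $v\in\mathcal C$, the Cauchy–Schwarz and Hölder inequalities give

$$I(v)=(F(v),v)\le\|F(v)\|=(F(v),Sv)\le I(v)^{p/q}I(Sv)^{1/q}.$$

Hence $I(Sv)\ge I(v)$, with equality only if $Sv=v$. The set $F(\mathcal C)$ is precompact in $\mathcal H$, and $\|F(S^nv)\|\ge I(v)>0$. So the orbit $(S^nv)$ has a limit point $v_*\in\mathcal C$. By continuity,

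$$I(Sv_*)=\lim_nI(S^nv)=I(v_*),$$

and $v_*$ is a fixed point.

*Every fixed point is attracting.* Let $v_*=u/\|u\|$ be a fixed point. The map $S$ is $C^1$ near $v_*$ in the radial subspace of $\mathcal H$. Since $\|F(v_*)\|=\|u\|^{1-p}$, we have

$$S'(v_*)u=0,\qquad S'(v_*)\phi=p\,G(u^{p-1}\phi)\quad\text{for radial }\phi\perp u .$$

The operator $\phi\mapsto G(u^{p-1}\phi)$ is self-adjoint and positive on $\mathcal H$. On the radial functions orthogonal to $u$, its norm is $1/\mu_2$. By Proposition 8, $\|S'(v_*)\|=p/\mu_2<1$. So $S$ is a contraction on a small ball about $v_*$.

It follows that every orbit in $\mathcal C$ converges to a fixed point, and that each basin of attraction is relatively open. The basins are nonempty and disjoint, and they cover the connected set $\mathcal C$. Hence there is exactly one fixed point. This proves Theorem 2 for $p<p^*$.

### 6.2. The critical exponent

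Let $\Omega=B$ and $N>2s$. By (F3), the Dirichlet inverse $G_0$ of $(-\Delta)^s$ is compact on $C(\overline B)$. Since $\lambda>-\lambda_1$, the operator $\mathrm{Id}+\lambda G_0$ is injective, hence invertible. So $G=(\mathrm{Id}+\lambda G_0)^{-1}G_0$ is compact on $C(\overline B)$.

Consider

$$\mathcal F(p,v)=v-G(v_+^p),\qquad p>1,\quad v\in C(\overline B).$$

Both $\mathcal F$ and $\partial_v\mathcal F$ are continuous. Since $G$ preserves nonnegativity, the nonzero zeros of $\mathcal F(p,\cdot)$ are positive solutions of (1).

Let $u$ be a positive solution for $p=p^*$. It lies in $C(\overline B)$ by (F3) and (F4). The operator

$$\partial_v\mathcal F(p^*,u)=\mathrm{Id}-p^*G(u^{p^*-1}\,\cdot\,)$$

is injective by Theorem 1, hence invertible by the Fredholm alternative. By the implicit function theorem, $u$ lies on a continuous branch of positive solutions defined for $p$ near $p^*$.

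Two distinct positive solutions at $p^*$ would therefore give two distinct positive solutions for some $p<p^*$. This contradicts Section 6.1 and completes the proof of Theorem 2. ∎
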